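\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\vol}{\operatorname{vol}}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Contractible dual complexes]{Contractible dual complexes of Calabi--Yau degenerations and smoothable lc singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

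\begin{abstract}
We study dual complexes whose minimal strata have positive dimension.
We prove that every non-maximal degeneration of Calabi--Yau hypersurfaces, or of strict Calabi--Yau complete intersections, in a Fano variety has contractible dual complex.
For smooth fibers, this says that the Berkovich space is contractible.
We also prove that a $\qq$-Gorenstein smoothable isolated log canonical singularity of positive coregularity has contractible dual complex.
Both results hold in every dimension, and both come from Lefschetz theorems for the full homotopy type.
To prove them, we attach to each log Calabi--Yau pair a concave function that measures the volume of its minimal log canonical centers.
Its derivatives behave like extremal rays and tell us how to collapse the dual complex.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The dual complex of a simple normal crossing divisor records how its components meet.
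For the exceptional divisor of a resolution, or the special fiber of a degeneration, its homotopy type is independent of choices.
It accounts for much of the local topology of a singularity.
For instance, Kapovich and Koll\'ar used it to realize every finitely presented group as a local fundamental group~\cite{KK14}.
At the other extreme, de Fernex, Koll\'ar, and Xu proved that it is contractible for klt singularities and for degenerations of rationally connected varieties~\cite{dFKX17}. See~\cite{Bur26} for a recent extension.

Log canonical singularities and Calabi--Yau degenerations lie between these extremes.
Koll\'ar~\cite{Kol11} and Figueroa and Moraga~\cite{FM23} constructed lc singularities whose dual complexes have the fundamental group of any closed surface, or of any closed $3$-manifold embedded in $\rr^4$.
Their examples come from reducible Calabi--Yau varieties that need not be smoothable.
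For limits of smooth varieties, which are the objects that appear in moduli theory, a much simpler picture is expected.
As in Kulikov's classification for K3 surfaces, the dual complex should be a sphere or a ball~\cite{KS06,KX16,Xu18}.
The two cases are distinguished by the \emph{coregularity}, that is, the dimension of the minimal strata.
Coregularity zero should give spheres and positive coregularity should give balls.

Hodge theory confirms this picture with rational coefficients, and the fundamental group can also be controlled~\cite{NX16,KX16,KLSV18}.
In low dimensions, this determines the homotopy type.
In higher dimensions, these methods do not see torsion in homology, and torsion is a real phenomenon: rational singularities have $\qq$-acyclic dual complexes that need not be contractible~\cite{Pay13,KK14}.
In this article, we determine the homotopy type in positive coregularity, in all dimensions, for complete intersection degenerations and for smoothable singularities.

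\subsection{Calabi--Yau degenerations}
Fix a smooth pointed curve $(C;o)$ and write $C^\circ=C\setminus\{o\}$.
A family $\X\to C^\circ$ of $n$-dimensional Calabi--Yau varieties has a dual complex $\D(\X)$, defined by a minimal dlt model over $C$.
The degeneration is \emph{maximal} if $\dim\D(\X)=n$.
A \emph{strict} Calabi--Yau manifold is a simply connected projective manifold with holonomy ${\rm SU}(n)$.

\begin{introthm}\label{introthm:ci}
Let $\W\to C^\circ$ be a family of Fano varieties.
Let $\X_1,\dots,\X_c$ be prime $\qq$-Cartier divisors on $\W$ that are nef over $C^\circ$.
Assume that $(\W,\sum\X_i)$ is dlt, that $K_\W+\sum\X_i\sim_{\qq,C^\circ}0$, and that $\X=\X_1\cap\dots\cap\X_c$ has connected fibers of dimension $n\geq1$.
Assume that either
\begin{enumerate}
\item[(i)] every $\X_i$ is ample over $C^\circ$, or
\item[(ii)] the general fiber of $\X$ is a strict Calabi--Yau manifold.
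\end{enumerate}
If the degeneration $\X$ is not maximal, then $\D(\X)$ is contractible.
\end{introthm}

The theorem covers Calabi--Yau complete intersections in projective spaces and Grassmannians, anticanonical hypersurfaces in toric Fano varieties, and the strict Calabi--Yau manifolds defined by nef partitions.
Nothing is assumed about the special fiber, and the ambient variety may degenerate as well.
When the fibers of $\X$ are smooth, $\D(\X)$ is the essential skeleton, and it is a deformation retract of the Berkovich space of $\X$ over $\cc(\!(t)\!)$ by~\cite{NX16}.
Thus, this Berkovich space is contractible.

\subsection{Log canonical singularities}
The local statement shows that the flexibility found in~\cite{Kol11,FM23} disappears for smoothable singularities of positive coregularity.

\begin{introthm}\label{introthm:sing}
Let $(X;x)$ be a log canonical singularity whose non-klt locus is $\{x\}$.
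Assume that $X$ is a Cartier divisor on a klt variety.
If $(X;x)$ has positive coregularity, then $\D(X;x)$ is contractible.

In particular, this holds for isolated non-klt lc singularities of positive coregularity that are complete intersections or, more generally, admit a $\qq$-Gorenstein smoothing.
\end{introthm}

\subsection{A Lefschetz theorem}
The Lefschetz hyperplane theorem holds for the rational cohomology of Berkovich spaces, but it fails in general with integer coefficients~\cite{Pay15}.
For non-maximal anticanonical divisors, it holds in the strongest possible form.

\begin{introthm}\label{introthm:lefschetz}
Let $\W\to C^\circ$ be a family of smooth projective varieties.
Let $\X\subset\W$ be a family of smooth connected anticanonical divisors of positive dimension, with big normal bundle.
If the degeneration $\X$ is not maximal, then $\D(\X)$ is homotopy equivalent to the dual complex of the special fiber of any snc model of $\W$.
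\end{introthm}

Theorem~\ref{thm:lefschetz} gives a version for singular pairs and higher codimension.

\subsection{The core volume}
The proof in~\cite[Theorem 19]{dFKX17} collapses a dual complex along an extremal ray $R$.
It pairs each contracted stratum with its intersection with a divisor that is positive on $R$.
On a minimal Calabi--Yau model, there are no negative rays to contract.
We keep the pairing argument, but we obtain the rays in another way.

To a log Calabi--Yau pair $(S,\Delta)$ of coregularity $d>0$ and a polarization $L$, we attach a number $\mu(S,L)$, the \emph{core volume}.
Roughly, it is the largest value of $(N^d\cdot Z)^{1/d}$, where $Z$ is a minimal stratum of a crepant model and $N\leq L$ is nef.
The motivating case is that of a torus action with quotient of dimension $d$.
There, one maximizes a power of the Duistermaat--Heckman density, which is concave on the moment polytope~\cite{Oko96}.
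In general there is no torus.
The main point is that $\mu(S,L)$ can be computed from any single component of the boundary (Theorem~\ref{thm:core}).
This makes $\mu$ concave, and its derivatives are the curve classes that we need.
We obtain the following analog of the soul theorem of Cheeger and Gromoll~\cite{CG72}, valid for all non-maximal degenerations.

\begin{introthm}\label{introthm:soul}
Let $(Y,B)\to C$ be a $\qq$-factorial simplicial minimal dlt model of a non-maximal Calabi--Yau degeneration.
Let $H$ be a general ample $\rr$-divisor class on $Y$ over $C$.
Then, the dual complex of $Y_o$ collapses onto the subcomplex formed by the strata $S$ for which $\mu(S,H|_S)$ is largest.
\end{introthm}

We call this subcomplex the \emph{soul}.
Theorems~\ref{introthm:ci} and~\ref{introthm:lefschetz} follow by showing that a divisor and its ambient variety have the same soul.
We do not prove that the dual complexes above are homeomorphic to balls.
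We also do not treat coregularity zero, or Calabi--Yau manifolds with no suitable ambient variety.

Section~\ref{sec:prelim} collects the results that we cite.
Section~\ref{sec:core} constructs the core volume, and Section~\ref{sec:collapse} uses it to collapse dual complexes.
Degenerations are treated in Section~\ref{sec:degen} and singularities in Section~\ref{sec:sing}.
Section~\ref{sec:examples} contains examples and questions.

\section{Preliminaries}\label{sec:prelim}

We work over $\cc$ and follow the terminology of~\cite{KM98,Kol13}.
Boundaries are effective $\qq$-divisors.
A \emph{contraction} is a projective surjective morphism of normal varieties with connected fibers.
A \emph{family} over a curve is a contraction onto that curve.

\subsection{Dual complexes}
Let $(Y,B)$ be a dlt pair.
Its \emph{strata} are $Y$ and the irreducible components of the intersections of components of $\lfloor B\rfloor$.
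Every stratum $S$ is normal.
Adjunction gives a dlt pair $(S,B_S)$ whose strata are the strata of $(Y,B)$ contained in $S$; see~\cite[\S4.2]{Kol13}.
We always regard $S$ as a pair in this way.

The \emph{dual complex} $\D(\lfloor B\rfloor)$ has one $k$-cell for each stratum of codimension $k+1$.
We say that $(Y,B)$ is \emph{simplicial} if every non-empty intersection of components of $\lfloor B\rfloor$ is irreducible.
Suppose that $(Y,B)$ is $\qq$-factorial and simplicial, and that a component $D$ of $\lfloor B\rfloor$ meets a stratum $S\not\subset D$.
Then $D|_S$ is a positive multiple of the prime divisor $S\cap D$.

A minimal model program replaces the dual complex of a dlt pair by a subcomplex~\cite[Lemma 16]{dFKX17}, so it preserves simplicial pairs.
Apply the usual construction of dlt modifications~\cite[\S1.4]{Kol13} to a log resolution with simplicial dual complex.
We see that every lc pair has a $\qq$-factorial simplicial dlt modification on which finitely many given lc places are divisors.
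Every exceptional divisor of such a modification is an lc place.
A dlt pair also has a small $\qq$-factorial dlt modification.

\begin{theorem}[{\cite[Proposition 11 and Theorems 2, 3, 4]{dFKX17}}]\label{thm:dfkx}
The following statements hold.
\begin{enumerate}
\item Crepant birational dlt pairs have PL homeomorphic dual complexes.
\item Let $(Y,B)$ be dlt and let $g\colon Y'\to Y$ be a projective resolution such that $g^{-1}(\lfloor B\rfloor)$ is an snc divisor. Then $\D(g^{-1}(\lfloor B\rfloor))$ is homotopy equivalent to $\D(\lfloor B\rfloor)$.
\item If the fiber of a resolution over a klt point is an snc divisor, then its dual complex is contractible.
\item If a smooth variety is projective over a curve, with rationally connected general fiber, then the dual complex of any snc fiber is contractible.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorems 4.40 and 4.45]{Kol13}}]\label{thm:links}
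Let $(Y,B)$ be dlt and let $f\colon Y\to T$ be a contraction with $K_Y+B\sim_{\qq,T}0$.
Let $s\in T$ be a point, not necessarily closed.
Any two strata that are minimal among those whose image contains $s$ are crepant birational over $T$.
\end{theorem}

\subsection{Coregularity}
A \emph{log Calabi--Yau pair} is a projective lc pair $(S,\Delta)$ with $K_S+\Delta\sim_\qq0$.
A \emph{model} of it is a $\qq$-factorial dlt log Calabi--Yau pair that is crepant birational to it.
By Theorems~\ref{thm:dfkx} and~\ref{thm:links}, the minimal strata of all models have the same dimension, called the \emph{coregularity}.
A model \emph{contains} an lc place $D$ if $D$ is a divisor on it.
In that case, $D$ is a log Calabi--Yau pair of the same coregularity.
Up to crepant birational equivalence, this pair does not depend on the model.

Let $(X;x)$ be an lc singularity with non-klt locus $\{x\}$.
Its dual complex $\D(X;x)$ is that of a dlt modification.
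Its coregularity is $\dim X-1-\dim\D(X;x)$, which is the dimension of the minimal strata.

A \emph{Calabi--Yau degeneration} is a family $\X\to C^\circ$ with a klt boundary $B^\circ$ such that $K_\X+B^\circ\sim_{\qq,C^\circ}0$.
We may shrink $C$ around $o$, and we assume that it is affine.
A \emph{minimal dlt model} is a family $(Y,B)\to C$ of the following kind: the pair is dlt, it is crepant birational to $(\X,B^\circ)$ over $C^\circ$, we have $K_Y+B\sim_{\qq,C}0$, and $\lfloor B\rfloor$ is the reduced fiber $Y_o$.
Two such models are crepant birational, so $\D(\X):=\D(Y_o)$ is well defined up to PL homeomorphism.
The degeneration is non-maximal exactly when the minimal strata have positive dimension.

\subsection{Classes}
Let $S$ be a projective variety.
A \emph{class} on $S$ is an element of $N^1(S')_\rr$, for some normal projective $S'$ birational to $S$.
We identify a class with its pull-backs, and we say that it \emph{lives on} $S'$.
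We write $L\preceq L'$ if $L'-L$ is pseudo-effective, and $L\prec L'$ if $L'-L$ is big.
If $D$ is a prime divisor over $S$, then $L|_D$ is a well-defined class on $D$.

\section{The core volume}\label{sec:core}

In this section, all log Calabi--Yau pairs have coregularity $d>0$.
A class is \emph{admissible} if it is nef and lives on a model.
The restriction of an admissible class to an lc place is again admissible.

\subsection{Definition and statement}

\begin{definition}
We define the \emph{core volume} $\mu(S,L)$ of a pseudo-effective class $L$ on a log Calabi--Yau pair $(S,\Delta)$ by induction on $\dim S$.
If the pair is klt, then $\dim S=d$ and we set $\mu(S,L)=\vol(L)^{1/d}$.
Otherwise, for $L$ big and an lc place $D$, set
\[
\mu_D(S,L)=\sup\{\mu(D,N|_D)\mid N\prec L,\ N\text{ is ample on a model containing }D\}.
\]
For $L$ big, set $\mu(S,L)=\sup_D\mu_D(S,L)$.
For any other pseudo-effective $L$, set $\mu(S,L)=\inf\{\mu(S,L')\mid L\prec L'\}$.
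\end{definition}

The function $\mu$ depends only on the crepant birational class of the pair.
For a stratum or an lc place $\Sigma$, we abbreviate $\mu(\Sigma,L|_\Sigma)$ to $\mu(\Sigma,L)$.

\begin{theorem}\label{thm:core}
Let $(S,\Delta)$ be a log Calabi--Yau pair of positive coregularity.
\begin{enumerate}
\item The function $\mu(S,-)$ is finite, homogeneous of degree one, non-decreasing for $\preceq$, and positive on big classes.
For $A$ big, $\mu(S,L)=\lim_{\epsilon\to0^+}\mu(S,L+\epsilon A)$.
\item For every lc place $D$ and every big class $L$, we have $\mu(S,L)=\mu_D(S,L)$.
\item If $P$ is admissible, $L$ and $L'$ are pseudo-effective, and $L+L'\preceq P$, then $\mu(S,L)+\mu(S,L')\leq\mu(S,P)$.
\end{enumerate}
\end{theorem}

On a fixed $N^1(S')_\rr$, statement (1) implies that $\mu$ is continuous on the big cone and upper semicontinuous on the pseudo-effective cone.
Statement (3) implies that $\mu$ is concave on the ample cone of a dlt log Calabi--Yau pair.

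\subsection{Subtracting a boundary component}
The next two lemmas do not involve $\mu$.

\begin{lemma}\label{lem:negativity}
Let $(S,\Delta)$ be a model, $D$ a component of $\lfloor\Delta\rfloor$, and $L\in N^1(S)_\rr$.
Let $N\prec L$ be a nef class.
There is $t\geq0$ such that, on a resolution $\pi\colon\widetilde S\to S$, we have $\pi^*(L-tD)\equiv N+G$, where $G$ is effective and does not contain the strict transform of $D$.
In particular, $N\preceq L-tD$ and $N|_D\preceq(L-tD)|_D$.
\end{lemma}

\begin{proof}
Choose $\widetilde S$ so that $N$ lives on it, and write $\pi^*L\equiv N+G_0$ with $G_0\geq0$.
Let $t$ be the coefficient of $D$ in $G_0$ and set $G=G_0-t\pi^*D$.
Then $-G$ is $\pi$-nef and $\pi_*G\geq0$.
The negativity lemma~\cite[Lemma 3.39]{KM98} gives $G\geq0$.
\end{proof}

\begin{lemma}\label{lem:mmp}
Let $(S,\Delta)$ be a model, $D$ a component of $\lfloor\Delta\rfloor$, and $L$ an ample class on $S$.
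Let $\tau$ be the largest $t$ for which $L-tD$ is pseudo-effective.
There are numbers $0=t_0\leq\dots\leq t_m=\tau$ and $\qq$-factorial log Calabi--Yau pairs $S=S_0,\dots,S_{m-1}$, all crepant birational to $(S,\Delta)$, with the following properties.
\begin{enumerate}
\item $D$ is a divisor $D_i$ on each $S_i$.
\item For $t\in[t_i,t_{i+1}]$, the transform $L_t$ of $L-tD$ on $S_i$ is nef, and $L_t\preceq L$.
At the endpoints, the classes defined by consecutive pairs agree.
\item There is a contraction $S_{m-1}\to T$ such that $D_{m-1}$ dominates $T$ and $L_\tau$ is pulled back from $T$.
\item If $N\prec L$ is nef, then $N|_D\preceq L_t|_D$ for some $t\in[0,\tau]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(S,\Delta-D)$ is dlt and $K_S+\Delta-D\equiv-D$ is not pseudo-effective.
Run its minimal model program with scaling of $L$.
By~\cite[Corollary 1.3.3]{BCHM10}, it ends with a Mori fiber space.
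The divisor $D$ is positive on every contracted ray, so it is never contracted and it dominates the base of the Mori fiber space.
This gives (1), (2), and (3).

For (4), take $t$ and $G$ from Lemma~\ref{lem:negativity}.
Then $t\leq\tau$, say $t\in[t_i,t_{i+1}]$.
We may assume that there is a morphism $q\colon\widetilde S\to S_i$.
Write $\pi^*(L-tD)\equiv q^*L_t+R$ with $R$ a $q$-exceptional divisor.
Then $q^*L_t\equiv N+(G-R)$, so $R-G$ is $q$-nef, and $q_*(G-R)\geq0$.
Hence $G-R\geq0$.
This divisor does not contain the strict transform of $D$, so we may restrict to $D$.
\end{proof}

\subsection{Comparing strata}

\begin{lemma}\label{lem:compare}
Let $(S,\Delta)$ be a dlt log Calabi--Yau pair, $D$ a component of $\lfloor\Delta\rfloor$, and $L\in N^1(S)_\rr$ a nef class.
Assume Theorem~\ref{thm:core} in dimension at most $\dim S$.
\begin{enumerate}
\item We have $\mu(D,L)\leq\mu(S,L)$.
\item Equality holds if $L$ is pulled back by a morphism $f\colon S\to T$ with $f(D)=f(S)$.
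\item Assume that $L$ is ample, $D$ is $\qq$-Cartier, and $\mu(D,L)<\mu(S,L)$.
Then $s\mapsto\mu(S,L+sD)$ is constant near $0$.
Moreover, there is $a>0$ such that $\mu(D,L-sD)\geq\mu(D,L)+as$ for all small $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pull everything back to a small $\qq$-factorial dlt modification, and let $A$ be ample on it.

(1) The class $L+\epsilon A$ is ample and $L+\epsilon A\prec L+2\epsilon A$.
Hence $\mu(D,L)\leq\mu(D,L+\epsilon A)\leq\mu(S,L+2\epsilon A)$.
Let $\epsilon\to0$.

(2) After Stein factorization, the general fiber of $f$ is irreducible of positive dimension, and $D$ cuts a non-zero divisor on it.
Let $\ell$ be a general complete intersection curve in this fiber.
It moves in a covering family, $L\cdot\ell=0$, and $D\cdot\ell>0$.
Fix $b>0$ such that $bA+D$ is ample.

Let $N\prec L+\epsilon A$ be nef and take $t$ from Lemma~\ref{lem:negativity}.
As $L+\epsilon A-tD$ is pseudo-effective, we have $t\leq\epsilon(A\cdot\ell)/(D\cdot\ell)$.
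Therefore
\[
N|_D\preceq(L+\epsilon A-tD)|_D\preceq(L+(\epsilon+tb)A)|_D\preceq(L+b'\epsilon A)|_D,
\]
where $b'$ does not depend on $N$ or $\epsilon$.
By Theorem~\ref{thm:core}.(2), we get $\mu(S,L+\epsilon A)\leq\mu(D,L+b'\epsilon A)$.
Let $\epsilon\to0$.

(3) Choose $\nu$ with $\mu(D,L)<\nu<\mu(S,L)$.
Choose $s_0>0$ such that, for $|u|\leq s_0$, the class $L+uD$ is ample on the original pair and $\mu(D,L+uD)<\nu$.
By Theorem~\ref{thm:core}.(2), the number $\mu(S,L+s_0D)$ is the supremum of $\mu(D,N)$ over admissible classes $N\prec L+s_0D$ with $\mu(D,N)>\nu$.
For such an $N$, Lemma~\ref{lem:negativity} gives $t\geq0$ with
\[
N\preceq L+(s_0-t)D\quad\text{and}\quad N|_D\preceq(L+(s_0-t)D)|_D.
\]
The second inequality forces $t>2s_0$, so the first gives $N\preceq L-s_0D$.
By (1), $\mu(D,N)\leq\mu(S,N)\leq\mu(S,L-s_0D)$.
Thus $\mu(S,L+s_0D)\leq\mu(S,L-s_0D)$.
By monotonicity, $\mu(S,L+sD)$ is constant for $|s|\leq s_0$.

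For the last claim, choose a nef class $N\prec L$ with $\mu(D,N)>\nu$.
Then $N|_D\preceq(L-tD)|_D$ for some $t>s_0$.
For $0\leq\lambda\leq s_0/t$, the class $(L-\lambda tD)|_D$ is admissible, and
\[
(1-\lambda)L|_D+\lambda N|_D\preceq(L-\lambda tD)|_D.
\]
Theorem~\ref{thm:core}.(3) on $D$ gives $\mu(D,L-\lambda tD)\geq\mu(D,L)+\lambda(\nu-\mu(D,L))$.
\end{proof}

\begin{lemma}\label{lem:sources}
Let $(S,\Delta)$ be a dlt log Calabi--Yau pair, and assume Theorem~\ref{thm:core} in dimension less than $\dim S$.
Let $f\colon S\to T$ be a contraction and $L$ a nef class pulled back from $T$.
If $\Sigma,\Sigma'\neq S$ are strata with $f(\Sigma')\subseteq f(\Sigma)$, then $\mu(\Sigma',L)\leq\mu(\Sigma,L)$.
\end{lemma}

\begin{proof}
Let $s$ be the generic point of $f(\Sigma')$.
Choose strata $Z'\subseteq\Sigma'$ and $Z\subseteq\Sigma$ that are minimal among those whose image contains $s$.
There is a chain of strata from $\Sigma'$ down to $Z'$, each a divisor in the previous one, and all of them have image $f(\Sigma')$.
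By Lemma~\ref{lem:compare}.(2), $\mu(\Sigma',L)=\mu(Z',L)$.
By Theorem~\ref{thm:links}, $\mu(Z',L)=\mu(Z,L)$.
By Lemma~\ref{lem:compare}.(1), $\mu(Z,L)\leq\mu(\Sigma,L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
In the klt case, the statements are the continuity and the log-concavity of the volume~\cite{LM09}.
Assume that the pair is not klt and that the theorem holds in smaller dimension.\\

\textit{Step 1:} We record the elementary properties of $\mu_D$.

On big classes, $\mu_D(S,-)$ is homogeneous, non-decreasing, and positive.
To see that it is finite, take an ample class $A\succ L$ on a model containing $D$.
By Lemma~\ref{lem:negativity}, every nef $N\prec L$ satisfies $N|_D\preceq(A-tD)|_D$ for some $t$ in a bounded interval.
Hence $N|_D$ is bounded above by a fixed class.

Homogeneity and monotonicity give $\mu_D(S,L+\epsilon A)\to\mu_D(S,L)$ for all big $L$ and $A$.
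Adding a small ample class to $P$ on a model containing $D$, we deduce:
\begin{equation}\label{eq:admissible}
\text{if $P$ is admissible, $L$ is big, and $P\preceq L$, then $\mu(D,P)\leq\mu_D(S,L)$.}
\end{equation}

\textit{Step 2:} We prove (2), and hence (1).

Let $D$ and $D'$ be lc places.
We must show that $\mu(D',N)\leq\mu_D(S,L)$ whenever $N\prec L$ is ample on a model.
Pull $N$ back to a model containing $D$ and $D'$, and add a small ample class.
It then suffices to prove that
\[
\mu(D',L)\leq c:=\mu_D(S,L)
\]
when $L$ is ample on a model $S$ containing both $D$ and $D'$.

Apply Lemma~\ref{lem:mmp} to $D$ and $L$.
By~\eqref{eq:admissible}, we have $\mu(D,L_t)\leq c$ for all $t\in[0,\tau]$.
For each $i$, let $g\colon Y\to S_i$ be a $\qq$-factorial simplicial dlt modification containing $D'$.
For $i=m-1$, Lemma~\ref{lem:sources} applied to $Y\to T$ gives
\[
\mu(D',L_\tau)\leq\mu(D,L_\tau)\leq c.
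\]
So it is enough to show, for each $i$, that
\begin{equation}\label{eq:step}
\mu(D',L_{t_i})\leq\max\{c,\mu(D',L_{t_{i+1}})\}.
\end{equation}

Write $g^*D_i=\sum e_jE_j$ with $e_j>0$.
The $E_j$ are lc places and $g(E_j)\subseteq D_i$.
By Lemma~\ref{lem:sources} applied to $g$,
\[
\mu(E_j,L_t)\leq\mu(D,L_t)\leq c\qquad\text{for all $t\in[t_i,t_{i+1}]$.}
\]
If $D'$ is one of the $E_j$, this proves~\eqref{eq:step}.
Assume that it is not.
Let $A$ be ample on $Y$ and fix $\delta>0$.
By upper semicontinuity and compactness, for all small $\epsilon>0$ we have
\[
\mu(E_j,L_t+\epsilon A)<c+\delta\qquad\text{for all $j$ and all $t\in[t_i,t_{i+1}]$.}
\]
Consider the continuous function $\phi(t)=\mu(D',L_t+\epsilon A)$ on $[t_i,t_{i+1}]$.
Suppose that $\phi(t)>c+\delta$.
For every class $M\in N^1(Y)_\rr$ near $L_t+\epsilon A$, and every $E_j$ that meets $D'$, we have
\[
\mu(E_j\cap D',M)\leq\mu(E_j,M)<\mu(D',M).
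\]
By Lemma~\ref{lem:compare}.(3) on $D'$, the function $\mu(D',-)$ is constant in the direction of each $E_j$ near $L_t+\epsilon A$.
Since $L_t=L_{t_i}-(t-t_i)\sum e_jE_j$ on $Y$, the function $\phi$ is constant near $t$.

Thus $\phi$ is locally constant on the set where it exceeds $c+\delta$.
By continuity, $\phi(t_i)\leq\max\{c+\delta,\phi(t_{i+1})\}$.
Letting $\epsilon\to0$ and then $\delta\to0$ gives~\eqref{eq:step}.
This proves (2).
Statement (1) now follows from Step 1 and the definition of $\mu$ on non-big classes.\\

\textit{Step 3:} We prove (3).

Fix an lc place $D$ and a model containing $D$ on which $P$ lives.
Let $A$ be ample on this model.
Let $N\prec L+\epsilon A$ and $N'\prec L'+\epsilon A$ be ample classes on models containing $D$.
The class $N+N'$ is nef and $N+N'\prec P+2\epsilon A$.
Lemma~\ref{lem:mmp}, applied to the ample class $P+2\epsilon A$, gives an admissible class $Q\preceq P+2\epsilon A$ with $N|_D+N'|_D\preceq Q|_D$.
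By (3) on $D$ and by~\eqref{eq:admissible},
\[
\mu(D,N)+\mu(D,N')\leq\mu(D,Q)\leq\mu(S,P+2\epsilon A).
\]
Take the supremum over $N$ and $N'$, use (2), and let $\epsilon\to0$.
\end{proof}

\section{Collapsing dual complexes}\label{sec:collapse}

In this section, we differentiate the core volume and use the result to collapse dual complexes.

\begin{notation}\label{not:setup}
Let $(Y,B)$ be a $\qq$-factorial simplicial dlt pair.
Let $f\colon Y\to T$ be a contraction onto an affine variety, with $K_Y+B\sim_{\qq,T}0$.
Write $\lfloor B\rfloor=\sum_{i\in I}D_i$.
Let $o\in T$ be a closed point such that $f^{-1}(o)=\bigcup_{i\in I_o}D_i$ for a subset $I_o\subseteq I$.

A subset $\sigma\subseteq I$ is a \emph{face} if $D_\sigma=\bigcap_{i\in\sigma}D_i$ is non-empty, where $D_\emptyset=Y$.
A face is \emph{vertical} if it meets $I_o$, and \emph{horizontal} otherwise.
For vertical $\sigma$, the stratum $D_\sigma$ is a log Calabi--Yau pair.
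By Theorem~\ref{thm:links}, all these pairs have the same coregularity.
\emph{We assume that it is positive.}

For a horizontal face $J$, let $\D_J$ be the simplicial complex of non-empty subsets $\sigma\subseteq I_o$ for which $\sigma\cup J$ is a face.
It is the dual complex of the fiber of $D_J$ over $o$.
\end{notation}

\subsection{Curve classes attached to strata}
For a vertical face $\sigma$, the function $\mu_\sigma(L)=\mu(D_\sigma,L)$ is concave on the ample cone of $Y$ over $T$.
Hence it is differentiable almost everywhere.
Fix an ample class $H$ at which all the $\mu_\sigma$ are differentiable.
This is the meaning of ``general'' in Theorem~\ref{introthm:soul}.
Let $\gamma_\sigma\in N_1(Y/T)_\rr$ be the differential of $\mu_\sigma$ at $H$.
By homogeneity, $\gamma_\sigma\cdot H=\mu_\sigma(H)>0$.

\begin{proposition}\label{prop:rays}
Let $\sigma$ be a vertical face.
\begin{enumerate}
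\item If $L|_{D_\sigma}$ is pseudo-effective, then $\gamma_\sigma\cdot L\geq0$.
If $L$ is ample over $T$, then $\gamma_\sigma\cdot L>0$.
\item Let $j\notin\sigma$ be such that $\sigma'=\sigma\cup\{j\}$ is a face.
Then either $\gamma_\sigma=\gamma_{\sigma'}$, or
\[
\gamma_\sigma\cdot H>\gamma_{\sigma'}\cdot H\quad\text{and}\quad\gamma_\sigma\cdot D_j=0>\gamma_{\sigma'}\cdot D_j.
\]
\item Let $J=\sigma\setminus I_o$.
Let $L$ be a $\qq$-divisor on $Y$ such that $L|_{D_J}$ is $\qq$-linearly equivalent to an effective divisor.
Then there are numbers $a_i\geq0$ with
\[
\gamma_\sigma\cdot L\geq\sum_{i\in\sigma\cap I_o}a_i\,\gamma_\sigma\cdot D_i.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The first claim is the monotonicity of $\mu$.
For the second, apply the first to $L-\epsilon H$.

(2) By Lemma~\ref{lem:compare}.(1), we have $\mu_\sigma\geq\mu_{\sigma'}$ on the whole ample cone.
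If equality holds at $H$, then the two differentials at $H$ agree.
Otherwise, apply Lemma~\ref{lem:compare}.(3) to the divisor $D_{\sigma'}\subset D_\sigma$.

(3) Let $G\sim_\qq L|_{D_J}$ be effective and take $i\in\sigma\cap I_o$.
For a suitable $a_i\geq0$, the divisor $G-a_iD_i|_{D_J}$ is effective and does not contain $D_{J\cup\{i\}}$.
Restrict it to this stratum and repeat.
In the end, $(L-\sum a_iD_i)|_{D_\sigma}$ is $\qq$-linearly equivalent to an effective divisor, and (1) applies.
\end{proof}

Let $\sigma$ be a vertical face and $j\in I$.
If $D_j$ is disjoint from $D_\sigma$, then $\gamma_\sigma\cdot D_j=0$ by (1).
So the proposition gives the following rules.
\begin{enumerate}
\item[(R1)] If $\gamma_\sigma\cdot D_j<0$, then $j\in\sigma$.
\item[(R2)] If $\gamma_\sigma\cdot D_j>0$, then $\sigma\cup\{j\}$ is a face and $\gamma_{\sigma\cup\{j\}}=\gamma_\sigma$.
\item[(R3)] If $\gamma_\sigma\cdot D_j\geq0$ and $\sigma\setminus\{j\}$ is vertical, then $\gamma_{\sigma\setminus\{j\}}=\gamma_\sigma$.
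\item[(R4)] If $\sigma\subseteq\sigma'$ are vertical and $\gamma_\sigma\neq\gamma_{\sigma'}$, then $\gamma_\sigma\cdot H>\gamma_{\sigma'}\cdot H$.
\end{enumerate}

\subsection{The filtration}
List the distinct classes $\gamma_\sigma$ as $\gamma^1,\dots,\gamma^r$, in such a way that $\gamma^k\cdot H$ is non-increasing in $k$.
The \emph{label} of a simplex $\sigma\in\D_J$ is $\gamma_{\sigma\cup J}$.
Let $\D_J^k$ be the set of simplices with label in $\{\gamma^1,\dots,\gamma^k\}$.
By (R4), it is a subcomplex of $\D_J$, and $\D^k_{J'}\subseteq\D^k_J$ for horizontal faces $J\subseteq J'$.

We say that $\gamma^k$ is \emph{regular} if $\gamma^k\cdot D_i<0<\gamma^k\cdot D_j$ for some $i,j\in I_o$.
We say that it is \emph{balanced} if $\gamma^k\cdot D_i=0$ for all $i\in I_o$.

\begin{lemma}\label{lem:filtration}
Let $J$ be a horizontal face.
\begin{enumerate}
\item If $\gamma^k$ is regular, then $\D_J^k$ collapses to $\D_J^{k-1}$.
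\item If $\gamma^k$ is balanced, then $\D_J^k\setminus\D_J^{k-1}$ is a union of connected components of $\D_J^k$.
\item If $j\in J$ and $\gamma^k\cdot D_j>0$, then the simplices with label $\gamma^k$ are the same in $\D_J$ and in $\D_{J\setminus\{j\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $i,j\in I_o$ with $\gamma^k\cdot D_i<0<\gamma^k\cdot D_j$.
By (R1), every simplex with label $\gamma^k$ contains $i$, so it stays non-empty when $j$ is removed.
By (R2) and (R3), these simplices come in pairs $(\sigma,\sigma\cup\{j\})$ with $j\notin\sigma$.
Remove the pairs in order of decreasing dimension.
Any simplex of $\D_J^k$ that contains $\sigma$ has label $\gamma^k$.
Unless it is $\sigma$ or $\sigma\cup\{j\}$, it belongs to a pair of larger dimension and has already been removed.
Thus each removal is an elementary collapse.

(2) By (R3), the simplices with label $\gamma^k$ form a subcomplex.
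Its complement in $\D_J^k$ is the subcomplex $\D_J^{k-1}$.

(3) This follows from (R2) and (R3).
\end{proof}

\section{Calabi--Yau degenerations}\label{sec:degen}

In this section, we prove Theorems~\ref{introthm:ci},~\ref{introthm:lefschetz}, and~\ref{introthm:soul}.

\subsection{The soul}

\begin{proposition}\label{prop:soul}
In Notation~\ref{not:setup}, let $T=C$ be a curve.
Let $J$ be a horizontal face such that $D_J\to C$ has connected fibers.
Then exactly one balanced class $\beta_J$ is a label of $\D_J$.
The simplices with this label form a subcomplex $\mathcal S_J$, and $\D_J$ collapses to $\mathcal S_J$.
Moreover, $\mathcal S_J$ consists of the simplices $\sigma$ for which $\mu_{\sigma\cup J}(H)$ is largest.
\end{proposition}

\begin{proof}
The fiber $f^*(o)=\sum_{i\in I_o}m_iD_i$ has positive coefficients and is numerically trivial over $C$.
Hence every $\gamma^k$ is regular or balanced.
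By Lemma~\ref{lem:filtration}, a regular class does not change the number of connected components of $\D_J^k$.
A balanced class that occurs as a label increases this number.
Since $\D_J^0$ is empty and $\D_J$ is connected, the first label that occurs is balanced and all later labels are regular.
This proves the first two claims.
Any label with the largest value of $\gamma^k\cdot H$ could have been listed first, so the last claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm:soul}]
Apply Proposition~\ref{prop:soul} with $J=\emptyset$.
\end{proof}

\subsection{The Lefschetz theorem}

\begin{theorem}\label{thm:lefschetz}
Let $\W\to C^\circ$ be a family with a dlt boundary $B^\circ$ such that $K_\W+B^\circ\sim_{\qq,C^\circ}0$.
Assume that the components $\X_1,\dots,\X_c$ of $\lfloor B^\circ\rfloor$ are $\qq$-Cartier, that $\X=\bigcap\X_i$ has connected fibers of positive dimension, and that $\sum\X_i$ is big on the general fiber $X$ of $\X$.
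If the degeneration $\X$ is not maximal, then there is an index $j$ with the following properties.
\begin{enumerate}
\item $\X_j|_X$ is not $\qq$-linearly trivial.
\item $\D(\X)$ is homotopy equivalent to the dual complex of the special fiber of an snc model of $\bigcap_{i\neq j}\X_i$.
\end{enumerate}
For $c=1$, the empty intersection is $\W$.
\end{theorem}

\begin{proof}
\textit{Step 1:} We construct a model as in Notation~\ref{not:setup}.

Apply Theorem~\ref{thm:links} to a general fiber of $\W$.
Every minimal stratum has the dimension of $X$, so it lies in all the $\X_i$ and equals $X$.
Hence every stratum contains $X$.
Distinct components of an intersection of boundary divisors of a dlt pair are disjoint.
So each intersection of some of the $\X_i$ is irreducible, with connected fibers.

Let $\overline\W\to C$ be a normal projective extension of $\W$.
Take a log resolution $Y'\to\overline\W$, with snc special fiber, that is an isomorphism at the generic points of the strata of $(\W,B^\circ)$ and extracts no lc place of this pair.
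After shrinking $C$, every exceptional divisor dominates $C$ or lies over $o$.
Let $\Gamma$ be the sum of the strict transform of $B^\circ$, the reduced fiber over $o$, and the exceptional divisors that dominate $C$, the last ones with coefficient $1-\epsilon$ for a small $\epsilon>0$.
After blowing up strata over $o$, we may assume that $(Y',\Gamma)$ is simplicial.

We use the following result of Hacon and Xu~\cite[Theorem 1.1 and Corollary 2.9]{HX13}.
Suppose that a $\qq$-factorial dlt pair has a good minimal model over an open subset of the base, and that the image of every stratum meets this subset.
Then a minimal model program with scaling over the whole base ends with a good minimal model.
We may apply it to $\Gamma$, because subtracting a small multiple of the fiber over $o$ removes the strata over $o$ and does not change the program.

Run such a program first over $\overline\W$.
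Over $C^\circ$, it ends with a small crepant modification of $(\W,B^\circ)$.
Then run one over $C$, which is an isomorphism over $C^\circ$.
We obtain a $\qq$-factorial simplicial dlt pair $(Y,B)$ with $K_Y+B\sim_{\qq,C}0$.
The divisor $\lfloor B\rfloor$ consists of the reduced fiber over $o$ and the strict transforms $D_1,\dots,D_c$ of the $\X_i$.

Let $J=\{1,\dots,c\}$.
For $J'\subseteq J$, the stratum $D_{J'}$ is birational to $\bigcap_{i\in J'}\X_i$.
The stratum $D_J$ is a minimal dlt model of $\X$, so $\D_J=\D(\X)$.
As $\X$ is not maximal, the vertical strata have positive coregularity.\\

\textit{Step 2:} We compare the souls.

Let $\beta=\beta_J$ be the balanced class of Proposition~\ref{prop:soul}, and let $A$ be an ample divisor on $Y$.
The divisor $D_1+\dots+D_c$ is big on the general fiber of $D_J$.
So, for $m\gg0$, the restriction of $m(D_1+\dots+D_c)-A$ to $D_J$ is $\qq$-linearly equivalent to an effective divisor.
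Since $\beta$ is balanced, Proposition~\ref{prop:rays} gives
\[
m\,\beta\cdot(D_1+\dots+D_c)\geq\beta\cdot A>0.
\]
Choose $j\in J$ with $\beta\cdot D_j>0$.
If $\X_j|_X$ were $\qq$-linearly trivial, then $-D_j|_{D_J}$ would be $\qq$-linearly equivalent to an effective divisor.
Proposition~\ref{prop:rays}.(3) would give $\beta\cdot D_j\leq0$.
This proves (1).

Let $J'=J\setminus\{j\}$.
By Lemma~\ref{lem:filtration}.(3), the simplices with label $\beta$ are the same in $\D_J$ and in $\D_{J'}$.
Hence $\beta_{J'}=\beta$ and $\mathcal S_{J'}=\mathcal S_J$.
Both $\D_J$ and $\D_{J'}$ collapse to this complex, so they are homotopy equivalent.

Finally, subtract a small multiple of $D_j|_{D_{J'}}$ from the boundary of $D_{J'}$.
This gives a dlt pair whose reduced boundary is the fiber over $o$.
Theorem~\ref{thm:dfkx}.(2) now gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm:lefschetz}]
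Take $c=1$ in Theorem~\ref{thm:lefschetz}.
The homotopy type of the dual complex of the special fiber is the same for all snc models of $\W$; see, e.g.,~\cite{Pay13}.
\end{proof}

\subsection{Complete intersections}

\begin{proof}[Proof of Theorem~\ref{introthm:ci}]
Since $\sum\X_i$ is ample over $C^\circ$, Theorem~\ref{thm:lefschetz} applies.
Let $j$ be the index that it provides, and let $S$ be a general fiber of $\bigcap_{i\neq j}\X_i$.
By Theorem~\ref{thm:dfkx}.(4), it suffices to prove that $S$ is rationally connected.

Adjunction for the pair $(\W,\sum_{i\neq j}\X_i)$ gives a klt pair $(S,\Delta)$ with
\[
-(K_S+\Delta)\sim_\qq M:=\X_j|_S.
\]
The divisor $M$ is supported on the corresponding fiber $X$ of $\X$.
In case (i), the pair $(S,\Delta)$ is log Fano, so $S$ is rationally connected by~\cite{Zha06}.

Assume (ii).
Nef divisors on a klt Fano variety are semiample, so $M$ is semiample.
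As $M|_X$ is not $\qq$-linearly trivial, we have $\kappa(S,M)\geq2$.
Let $S\dashrightarrow R$ be the maximal rationally connected fibration, with $R$ smooth and projective, and let $F$ be its general fiber.
For a projective klt pair with $-(K_S+\Delta)$ nef, Ejiri and Gongyo~\cite[Corollary 5.2]{EG19} prove that
\[
\kappa(S,-(K_S+\Delta))\leq\kappa(F,-(K_S+\Delta)|_F).
\]
Hence $\dim F\geq2$ and $M|_F\neq0$.
It follows that $p:=\dim R\leq n-1$ and that $X$ dominates $R$.

Suppose that $p>0$.
The variety $R$ is not uniruled~\cite{GHS03}, so $K_R$ is pseudo-effective~\cite{BDPP13}.
Its pull-back defines a rank one subsheaf of $\Omega_X^p$ of non-negative degree.
On the other hand, the holonomy group ${\rm SU}(n)$ acts irreducibly on $\bigwedge^p\cc^n$.
So $\Omega^p_X$ is stable of degree zero~\cite[Chapter V]{Kob87}, and its rank is at least two.
This is a contradiction.
We conclude that $R$ is a point.
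\end{proof}

\section{Log canonical singularities}\label{sec:sing}

In the local case, there are no balanced classes.
We compare the two filtrations step by step instead.

\begin{proof}[Proof of Theorem~\ref{introthm:sing}]
Let $X$ be a Cartier divisor on the affine klt variety $W$.
By inversion of adjunction~\cite{Kaw07,KM98}, after shrinking $W$, the pair $(W,X)$ is lc, it is plt away from $x$, and $\{x\}$ is an lc center.\\

\textit{Step 1:} We construct a model as in Notation~\ref{not:setup}.

Let $Y_0\to W$ be a $\qq$-factorial dlt modification of $(W,X)$.
Its reduced exceptional divisor $E_0$ is non-zero and lies over $x$.
For small $\delta>0$, the log pull-back of $(W,(1-\delta)X)$ to $Y_0$ is a klt pair with effective boundary.
By~\cite{BCHM10}, we can run a $(-E_0)$-minimal model program over $W$.
It ends with $Y_1\to W$ on which $-E_1$ is nef over $W$, where $E_1$ is the transform of $E_0$.
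On a common resolution, the pull-back of $E_1$ is at least that of $E_0$, so $E_1\neq0$.
By the negativity lemma, the support of $E_1$ is the whole fiber over $x$.

Let $(Y,B)$ be a $\qq$-factorial simplicial dlt modification of the log pull-back of $(W,X)$ to $Y_1$, and let $f\colon Y\to W$ be the induced morphism.
Since $E_1$ is $\qq$-Cartier, $f^{-1}(x)$ is a divisor.
We have $B=D_0+\sum_{i\in I_o}D_i$, where $D_0$ is the strict transform of $X$ and the other components form $f^{-1}(x)$.

The dlt pair on $D_0$ is crepant birational to $X$.
By Theorem~\ref{thm:dfkx}.(1), $\D_{\{0\}}$ is PL homeomorphic to $\D(X;x)$.
In particular, the vertical strata have positive coregularity.
By Theorem~\ref{thm:dfkx}.(2) and (3), applied to $(Y,B-D_0)$ and to $W$, the complex $\D_\emptyset$ is contractible.\\

\textit{Step 2:} We show that each $\gamma^k$ is regular or satisfies $\gamma^k\cdot D_0>0$.

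Let $A$ be ample on $Y$.
Both $Y$ and $D_0$ are birational over affine varieties.
So $-A$ and $-A|_{D_0}$ are $\qq$-linearly equivalent to effective divisors.
By Proposition~\ref{prop:rays}, there are $a_i\geq0$ with
\[
0>\gamma^k\cdot(-A)\geq\sum_{i\in I_o}a_i\,\gamma^k\cdot D_i.
\]
Thus $\gamma^k\cdot D_i<0$ for some $i\in I_o$.
If $\gamma^k$ is not regular, then $\gamma^k\cdot D_i\leq0$ for all $i\in I_o$.
We have $f^*X=D_0+\sum_{i\in I_o}m_iD_i$ with all $m_i>0$, and $\gamma^k\cdot f^*X=0$.
Hence $\gamma^k\cdot D_0>0$.\\

\textit{Step 3:} We show by induction on $k$ that $\D^k_{\{0\}}\hookrightarrow\D^k_\emptyset$ is a homotopy equivalence.

For $k=0$, both complexes are empty.
If $\gamma^k$ is regular, then both collapse to the previous stage by Lemma~\ref{lem:filtration}.(1).
Otherwise, $\gamma^k\cdot D_0>0$, and Lemma~\ref{lem:filtration}.(3) gives
\[
\D^k_\emptyset=\D^{k-1}_\emptyset\cup\D^k_{\{0\}}\quad\text{and}\quad\D^{k-1}_\emptyset\cap\D^k_{\{0\}}=\D^{k-1}_{\{0\}}.
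\]
A deformation retraction of $\D^{k-1}_\emptyset$ onto $\D^{k-1}_{\{0\}}$ then extends by the identity to one of $\D^k_\emptyset$ onto $\D^k_{\{0\}}$.
Taking $k=r$, we conclude that $\D(X;x)$ is contractible.\\

For the last assertion of the theorem, let $W$ be the total space of a $\qq$-Gorenstein smoothing of $X$ over a curve.
Near $x$, the pair $(W,X)$ is lc by inversion of adjunction, and $W\setminus X$ is smooth.
As $X$ is Cartier, $W$ is klt.
An isolated complete intersection singularity has such a smoothing, obtained by perturbing its equations.
\end{proof}

\section{Examples and questions}\label{sec:examples}

The first example shows that the ambient klt variety is needed in Theorem~\ref{introthm:sing}.

\begin{example}
Let $V$ be a projective snc surface with $K_V\sim0$ whose dual complex is a closed orientable surface $M$, as in~\cite{Kol11}.
Let $E$ be an elliptic curve.
Koll\'ar's construction (see also~\cite[\S4]{FM23}), applied to $V\times E$, gives an isolated $4$-dimensional lc singularity.
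It has coregularity one and its dual complex is $M$.
\end{example}

The second example shows that neither hypothesis of Theorem~\ref{introthm:lefschetz} can be dropped.

\begin{example}
Let $\X\subset\pp^3\times C^\circ$ be a general pencil of quartics degenerating to the coordinate tetrahedron.
Then $\D(\X)$ is a $2$-sphere, while the dual complex of the ambient family is a point.
This degeneration is maximal.
Now multiply both families by a fixed elliptic curve.
The dual complexes do not change and the degeneration is no longer maximal.
However, the normal bundle is no longer big.
\end{example}

Theorem~\ref{introthm:soul} does not require an ambient variety.
We used one only to identify the homotopy type of the soul.

\begin{question}
Is the soul of every non-maximal degeneration of strict Calabi--Yau manifolds contractible?
\end{question}

Our collapses say nothing about the links of the simplices that they remove.
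These links can be dual complexes of log Calabi--Yau pairs of coregularity zero, which are the subject of~\cite[Question 4]{KX16}.

\begin{question}
In Theorem~\ref{introthm:ci}, assume that the general fiber of $\X$ is a strict Calabi--Yau manifold.
Is $\D(\X)$ PL homeomorphic to a ball?
\end{question}

\end{document}
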